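\documentclass{amsart}

\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\dom}{\mathrm{dom}\,}
\newcommand{\Ports}{\mathrm{Ports}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\Ind}{\mathrm{Ind}(\Q)}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\da}{\mathsf{a}}
\newcommand{\db}{\mathsf{b}}
\newcommand{\dpp}{\mathsf{p}}

\begin{document}

\title[A Rice Theorem for Regular Tree Languages]{A Rice Theorem for the Wadge Hierarchy\\ of Regular Tree Languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is undecidable whether a regular language of infinite trees is analytic. Hence no algorithm decides Wadge reducibility of regular tree languages, even to one fixed deterministic language. This is an instance of a theorem in the style of Rice. Membership is undecidable for every pointclass between the analytic sets and the $C$-sets, for the Wadge class of every nontrivial parity game language, and for every pointclass that contains the differences of $\Sigma^0_3$ sets but not all Borel sets of finite rank.
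\end{abstract}

\maketitle

\section{Introduction}

A language of infinite words or trees is a subset of a Cantor space, and its topological complexity is measured by its position in the Wadge order of continuous reductions. For a regular word language this position can be computed from the automaton \cite{wagner}. A long line of work aims at the same result for trees, where the range of possible answers is far wider. Regular tree languages occur on all finite Borel levels \cite{skurcz} and on transfinite levels of the difference hierarchy of analytic sets \cite{fs}. The parity game languages form a strict hierarchy of non-Borel sets \cite{an}, and are complete for the finite levels of Kolmogorov's $R$-sets \cite{gmms}.

The known algorithms fall into two groups. The first group restricts the automaton. Niwi\'nski and Walukiewicz showed that a deterministic language is either $\Pi^0_3$ or $\Pi^1_1$-complete, and that one can tell which \cite{gap}. Murlak then computed the exact Wadge degree of every deterministic language \cite{murlak}. The Borel rank can be found for game automata \cite{fms}, and being Borel is decidable for B\"uchi automata \cite{sw}. The second group allows all automata and restricts the topological class. Decidability is known for the finite levels of the Wadge hierarchy, for the Boolean combinations of open sets and for $\Delta^0_2$ \cite{bcps}, as well as for $\Pi^0_2$ \cite{cms}. We know of no published answer for a class beyond the second Borel level. For context-free $\omega$-languages such questions are undecidable \cite{finkel}, but there even universality is undecidable, which is not the case for regular tree languages \cite{rabin}.

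We show that this programme cannot be completed, and that it fails for very coarse questions. One cannot decide whether a regular tree language is analytic, whether it is coanalytic, or whether it is a $C$-set. One cannot decide whether it reduces to any given nontrivial game language, or whether its degree is one of the deterministic degrees described in \cite{murlak}. Among the Borel classes, undecidability appears already for the differences of two $\Sigma^0_3$ sets. The only structural assumption we make about a class is closure under continuous preimages, and no determinacy hypothesis is needed.

Our main tool is a \emph{test}: a finite tree that certifies one bit, given the truth values of finitely many other facts. The set of tests depends on a counter machine. If the machine runs forever, tests can certify every Boolean function. If it halts, a certified bit can change only a bounded number of times as more facts become true. We attach tests to all the gates of an inductive definition, and ask that its fixed point passes them. In the first case this costs nothing. In the second, a reflection argument shows that the induction must end so early that its end can be recognised.

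Several ingredients have predecessors. Restarting a computation after a loss is a standard device for lossy counter machines \cite{mayr}, and our tests are related to population games \cite{population}. Kuperberg \cite{kuperberg} used a pointwise order on words to obtain an undecidable property of regular languages. Alternating chains of trees are central in \cite{bcps}. The comparison of stages of an induction is classical \cite{moschovakis,aczel}.

\section{Automata}\label{sect:automata}

Let $\Dir$ and $\Sigma$ be finite sets with at least two elements each. A \emph{tree} with directions $\Dir$ over the alphabet $\Sigma$ is a function $t\colon\Dir^*\to\Sigma$. The empty word is $\varepsilon$, and $I$ always stands for $\{0,1\}^*$. We write $[P]$ for $1$ if the statement $P$ holds, and for $0$ otherwise.

A language of trees is \emph{regular} if it is recognised by a nondeterministic parity automaton. Nondeterministic automata, alternating automata and monadic second order logic (MSO) are effectively equivalent \cite{rabin,thomas}. We shall describe languages in MSO and never write the automata down. Recall that MSO can say that a set is finite or that a subtree is in a given regular language. It can also count modulo $2$ along a path, and define the least fixed point of a definable monotone operator.

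Having more than two directions is only a convenience. Code the directions by binary words of one length, and let $h\colon\Dir^*\to I$ be the induced morphism. The map $s\mapsto s\circ h$ on binary trees is continuous, has a continuous right inverse, and its preimages effectively preserve regularity. So each regular language can be effectively replaced with a regular language of binary trees such that either one is a continuous preimage of the other.

For $\iota<\kappa$, a binary tree over $\{\exists,\forall\}\times\{\iota,\dots,\kappa\}$ describes a game between Eve and Adam, starting in the root. The first component of a letter names the player who chooses the next direction, and the second is the \emph{priority}. Eve wins a play if the greatest priority seen infinitely often is even. The \emph{game language} $W_{(\iota,\kappa)}$ consists of the trees on which Eve has a winning strategy. We use freely that parity games are determined.

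\section{Topology}\label{sect:topology}

All spaces below are homeomorphic to $2^\omega$, and all classes are boldface; see \cite{kechris} for background. We write $A\le_W B$ if $A$ is a continuous preimage of $B$, and $A\equiv_W B$ if this holds both ways. A \emph{pointclass} is a class of sets closed under continuous preimages. Its \emph{dual} consists of the complements of its members. A set is \emph{$\Gamma$-hard} if all sets in $\Gamma$ reduce to it. The class of finite Boolean combinations of sets from $\Gamma$ is $\BC(\Gamma)$, and $D_2(\Sigma^0_3)$ is the class of sets $A\cap B$ with $A\in\Sigma^0_3$ and $B\in\Pi^0_3$.

Let $\WW_{(\iota,\kappa)}$ be the class of sets reducible to $W_{(\iota,\kappa)}$. Its dual is $\WW_{(\iota+1,\kappa+1)}$. We have $\WW_{(0,1)}=\Pi^1_1$ and $\WW_{(1,2)}=\Sigma^1_1$, and each regular language is in some $\WW_{(\iota,\kappa)}$; see \cite{an,gmms}.

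Let $\Gamma$ be a pointclass containing the Borel sets. Define $\CC(\Gamma)$ as the least class that contains the clopen sets and, together with any $A_0,A_1,\ldots\subseteq Y$, contains
\begin{equation}\label{eq:operation}
\bigl\{y\in Y\colon ([y\in A_n])_{n\in\omega}\in B\bigr\}
\qquad\text{for all } B\subseteq2^\omega,\ B\in\Gamma .
\end{equation}
This class includes $\Gamma$, and it is closed under complements and countable unions. It does not change when $\Gamma$ is replaced with its dual. By induction, it is closed under Borel preimages. The class $\CC(\Pi^1_1)$ consists of the classical \emph{$C$-sets}, which form the least $\sigma$-algebra containing the open sets and closed under the Suslin operation.

\begin{lem}\label{diagonal}
No set in $\CC(\Gamma)$ is $\CC(\Gamma)$-hard.
\end{lem}

\begin{proof}
Let $H\subseteq Y$ be in $\CC(\Gamma)$. Take a Borel surjection $x\mapsto f_x$ from $2^\omega$ onto the Polish space of continuous maps $2^\omega\to Y$. The set $\{x\colon f_x(x)\notin H\}$ is in $\CC(\Gamma)$, and no $f_x$ reduces it to $H$.
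\end{proof}

We will often need reductions that stay inside a given set. A pair $(L_0,L_1)$ of disjoint languages \emph{computes} $A\subseteq Y$ if there is a continuous $f$ with $f(y)\in L_{[y\in A]}$ for all $y\in Y$. In that case $A\le_W L_1$.

\section{The Main Result}

Each pointclass $\Gamma$ gives rise to a decision problem.

\begin{center}
\fbox{\begin{tabular}{rl}
\textsc{Problem}: & Membership in $\Gamma$\\
\textsc{Input}: & A nondeterministic parity tree automaton $\mathcal A$\\
\textsc{Question}: & Is $L(\mathcal A)$ in $\Gamma$?
\end{tabular}}
\end{center}

\noindent Automata can be complemented, so the problems for $\Gamma$ and for its dual are equivalent.

\begin{thm}\label{main}
Let $\Gamma$ be a pointclass satisfying one of the following conditions.
\begin{enumerate}[\em(1)]
\item For some $\iota<\kappa$, the class $\Gamma$ contains $W_{(\iota,\kappa)}$ but no $\CC(\WW_{(\iota,\kappa)})$-hard set.
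\item The class $\Gamma$ includes $D_2(\Sigma^0_3)$ or its dual, but does not contain all Borel sets of finite rank.
\end{enumerate}
Then the halting problem is many-one reducible to membership in $\Gamma$. In particular, membership in $\Gamma$ is undecidable.
\end{thm}

By Lemma \ref{diagonal}, condition (1) holds whenever $\WW_{(\iota,\kappa)}\subseteq\Gamma\subseteq\CC(\WW_{(\iota,\kappa)})$.

\begin{cor}\label{classes}
Each of the following properties of a regular tree language $L$ is undecidable:
\begin{enumerate}[\em(1)]
\item $L$ is analytic; $L$ is coanalytic;
\item $L\in\BC(\Sigma^1_1)$; $L$ is in the $\sigma$-algebra generated by $\Sigma^1_1$; $L$ is a $C$-set;
\item $L\le_W W_{(\iota,\kappa)}$, for any fixed $\iota<\kappa$;
\item $L\in\Sigma^0_n$; $L\in\Pi^0_n$; $L\in\Delta^0_n$, for any fixed finite $n\ge4$.\qed
\end{enumerate}
\end{cor}

Let $D$ be the language of binary trees over $\{0,1\}$ in which no path has infinitely many $1$'s. It is deterministic and $\Pi^1_1$-complete, so it lies at the top of the hierarchy of \cite{murlak}.

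\begin{cor}
For a regular tree language $L$, it is undecidable whether $L\le_W D$, whether $L\equiv_W D$, and whether $L$ is Wadge equivalent to some deterministic language.
\end{cor}

\begin{proof}
The first property says that $L\in\Pi^1_1$. Let $L'$ be the language in which the root letter says whether the left subtree is to be checked against $L$ or against $D$. If $L\in\Pi^1_1$, then $L'\equiv_W D$. Otherwise $L'\notin\Pi^1_1$, whereas all deterministic languages are in $\Pi^1_1$.
\end{proof}

The direction of the reduction also matters: the automata with $L(\mathcal A)\notin\Gamma$ are not recursively enumerable. So for these classes there is no characterisation by effectively recognisable finite patterns of hardness, such as those of \cite{wagner,gap,murlak}.

The theorem does not cover all pointclasses. We make no claim about $\Pi^0_3$, about the class of all Borel sets, or about the intersections $\WW_{(\iota,\kappa)}\cap\WW_{(\iota+1,\kappa+1)}$.

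The proof is organised as follows. In Sect.~\ref{sect:tests} we turn a counter machine into a set of tests. In Sect.~\ref{sect:circuits} we describe the classes $\WW_{(\iota,\kappa)}$ by monotone circuits. The core of the argument is Sect.~\ref{sect:undertest}, where tests are attached to circuits. Iterating this construction gives the first part of Theorem \ref{main} (Sect.~\ref{sect:iteration}). The second part is proved in Sect.~\ref{sect:borel}, using tests but no circuits.

\section{Tests}\label{sect:tests}

Fix a deterministic two-counter machine $M$, started with both counters zero. Whether $M$ halts is a complete recursively enumerable problem \cite{minsky}. All the languages constructed below are obtained effectively from $M$.

We first make the resources of $M$ explicit. A \emph{token machine} has finitely many \emph{bins}, among them the bin $0$, and finitely many states, among them an initial state $q_0$ and two terminal states $\mathsf{stop}$ and $\mathsf{out}$. Each non-terminal state has one instruction $(r,r',q',q'')$, which means:
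\begin{quote}
if the bin $r$ is nonempty, move one token from $r$ to $r'$ and go to $q'$; otherwise go to $q''$.
\end{quote}
The \emph{run with $n$ tokens} starts in $q_0$, with $n$ tokens in the bin $0$ and the other bins empty.

Simulate $M$ by a token machine with the bin $0$, one bin for each counter, and a waste bin. An increment takes a token from the bin $0$, and a decrement moves a token to the waste. Before each step of $M$, one token is moved from the bin $0$ to the waste. The machine enters $\mathsf{out}$ when it finds the bin $0$ empty, and $\mathsf{stop}$ when $M$ halts. Thus, if $M$ does not halt, then for every $n\ge0$ the run with $n$ tokens ends in $\mathsf{out}$. If $M$ halts, then for large $n$ it ends in $\mathsf{stop}$.

Let $\Theta=\{\mathsf{end},\mathsf{empty},\mathsf{pick}_0,\mathsf{pick}_1\}$. Consider a finite $\Theta$-labelled tree $\theta$, with $\varepsilon\in\dom\theta\subseteq I$. A node $w$ labelled $\mathsf{end}$ is to be a leaf, a node labelled $\mathsf{empty}$ has the single child $w0$, and a node labelled $\mathsf{pick}_c$ has the children $w0$ and $w1$. Assign states to the nodes, starting from $q(\varepsilon)=q_0$. If $q(w)$ has the instruction $(r,r',q',q'')$, let
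\[
q(w0)=q''\ \text{ if }\theta(w)=\mathsf{empty},\qquad
q(w0)=q',\ \ q(w1)=q_0\ \text{ if }\theta(w)=\mathsf{pick}_c .
\]
The tree $\theta$ is a \emph{test} if all its inner nodes get non-terminal states and all its leaves get the state $\mathsf{out}$.

The \emph{ports} of $\theta$ are the elements of $\Ports(\theta)=\dom\theta\times\{1,2\}$. Each set $X\subseteq\Ports(\theta)$ will behave like a single token. We say that $X$ is \emph{picked} in $w$ if $w$ is labelled $\mathsf{pick}_0$ or $\mathsf{pick}_1$, $(w,1)\in X$, and $(w,2)\notin X$. The \emph{place} $\ell_X(w)$ is either a bin or the symbol $\dagger$, meaning ``lost''. Let $\ell_X(\varepsilon)=0$, and for an inner node $w$ with the instruction $(r,r',q',q'')$ let
\[
\ell_X(w0)=\begin{cases}r'&\text{if $X$ is picked in $w$,}\\ \ell_X(w)&\text{otherwise,}\end{cases}
\]
\[
\ell_X(w1)=\begin{cases}\dagger&\text{if $X$ is picked in $w$ or $\ell_X(w)=\dagger$,}\\ 0&\text{otherwise.}\end{cases}
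\]
So the left child continues the computation, and the right child restarts it without the picked token. For a \emph{colour} $c\in\{0,1\}$, the test \emph{accepts} $(X,c)$ if in every inner node $w$, with the instruction $(r,r',q',q'')$, the following hold:
\begin{enumerate}[$\bullet$]
\item if $\theta(w)=\mathsf{empty}$, then $\ell_X(w)\ne r$;
\item if $X$ is picked in $w$, then $\ell_X(w)=r$ and $\theta(w)=\mathsf{pick}_c$.
\end{enumerate}

A labelling $I\to\Theta$ \emph{carries} the test $\theta$ if it agrees with $\theta$ on $\dom\theta$. It carries at most one test, and carrying a given test is a clopen condition. States and places are computed by a finite automaton along the paths. Hence MSO can say that a labelling carries a test, and that this test accepts $(X,c)$.

The next two lemmas are all we shall need to know about tests.

\begin{lem}\label{certify}
Suppose that $M$ does not halt. For every function $\varphi\colon\{0,1\}^m\to\{0,1\}$ there are a test $\theta$ and sets $X(x)\subseteq\Ports(\theta)$, monotone in $x\in\{0,1\}^m$, such that $\theta$ accepts $(X(x),\varphi(x))$ for all $x$.
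\end{lem}

\begin{proof}
List $\{0,1\}^m$ as $x_1,\dots,x_n$ so that $x_i\le x_j$ coordinatewise implies $i\le j$. Regard these tuples as tokens. We build $\theta$ from the root down, keeping track of their places.

If $q(w)=\mathsf{out}$, make $w$ a leaf. Otherwise let $(r,r',q',q'')$ be the instruction of $q(w)$. If no token is in $r$, label $w$ with $\mathsf{empty}$. If there is one, choose such an $x_j$, label $w$ with $\mathsf{pick}_{\varphi(x_j)}$, and declare
\[
(w,1)\in X(x_i)\iff i\ge j,\qquad (w,2)\in X(x_i)\iff i>j .
\]
Then $X(x_i)$ is picked in $w$ exactly when $i=j$. No other ports are put in the sets $X(x_i)$. Monotonicity and both acceptance conditions hold by construction.

In each node, the state and the places of the tokens that are not lost form a configuration of the run with that many tokens. All these runs end in $\mathsf{out}$. So the state $\mathsf{stop}$ never occurs, and no path goes left forever. Each step to the right loses a token, so a path goes right at most $n$ times. By K\"onig's lemma, $\theta$ is finite.
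\end{proof}

\begin{lem}\label{bounded}
Suppose that $M$ halts. There is $N\ge1$ such that no test accepts all the pairs $(X_0,c_0),\dots,(X_N,c_N)$, if $X_0\subseteq\dots\subseteq X_N$ and $c_j\ne c_{j+1}$ for all $j<N$.
\end{lem}

\begin{proof}
Choose $N\ge1$ so that the run with $N+1$ tokens ends in $\mathsf{stop}$, and suppose that $\theta$ accepts such pairs. Since the sets increase, the indices $j$ for which $X_j$ is picked in a given node form an interval. They all have the same colour, so there is at most one of them.

We walk down $\theta$ and keep the following invariant: no $X_j$ is lost, and the state together with the places of $X_0,\dots,X_N$ is a configuration of the run with $N+1$ tokens. It holds in the root. In a node labelled $\mathsf{empty}$ the bin in question is indeed empty, so the invariant passes to the child. In a node labelled $\mathsf{pick}_c$ there are two cases. If one $X_j$ is picked, then it lies in the required bin, and we go left, to the next configuration. If none is picked, we go right. Nothing is lost, and we are back in the initial configuration.

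The walk ends in a leaf, whose state is $\mathsf{out}$. But this state does not occur in the run with $N+1$ tokens.
\end{proof}

Whenever $M$ is assumed to halt, $N$ denotes the number given by this lemma.

\section{Circuits and Games}\label{sect:circuits}

This section recasts some classical facts on inductive definitions \cite{moschovakis,aczel} and their relation to parity games \cite{bradfield,gmms}. We include proofs, since we need the facts in a specific form.

A \emph{quantifier} is a family $\Q$ of subsets of $I$ that is closed under supersets. Its dual is $\check\Q=\{S\colon I\setminus S\notin\Q\}$. A quantifier is \emph{regular} if the characteristic functions of its members form a regular tree language. Four simple examples are $\top$ (all sets), $\bot$ (no sets), $\forall=\{I\}$, and $\exists$ (all nonempty sets). Fix a regular quantifier $\Q$, and let
\[
\mathcal K=\{\top,\bot,\forall,\exists,\Q,\check\Q\}.
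\]

A \emph{circuit} over a space $Y$ is a countable set of \emph{gates}. Each gate $g$ has \emph{inputs} $g_w$, $w\in I$, which are again gates; cycles and infinite paths are allowed. It also has a \emph{kind} $K_g\in\mathcal K$, which is a locally constant function of $y\in Y$. For a fixed $y$, define the \emph{stages} by
\[
X_0=\emptyset,\qquad X_{\alpha+1}=\bigl\{g\colon\{w\colon g_w\in X_\alpha\}\in K_g\bigr\},
\]
taking unions at limit ordinals. The stages increase to the least fixed point $X_\infty$, whose members are the \emph{true} gates. The \emph{rank} $|g|$ is the least $\alpha$ with $g\in X_{\alpha+1}$, or $\infty$ if $g$ is not true. We leave the dependence on $y$ out of the notation. For each ordinal $\alpha$ we have $X_\alpha=\{g\colon|g|<\alpha\}$, and
\begin{equation}\label{eq:rank}
|g|\le\alpha\iff\{w\colon|g_w|<\alpha\}\in K_g .
\end{equation}

A gate \emph{defines} the set of those $y$ for which it is true. The sets defined by gates of circuits form a pointclass, denoted $\Ind$.

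We may take countable disjoint unions of circuits and add countably many new gates. Neither changes the ranks of the old gates. In particular, for a nonempty countable family of gates $g_n$ we may add gates $\bigwedge_n g_n$ and $\bigvee_n g_n$, of the kinds $\forall$ and $\exists$. Their ranks are $\sup_n(|g_n|+1)$ and $\min_n(|g_n|+1)$. A clopen set is defined by a single gate whose kind is $\top$ or $\bot$, depending on $y$. So $\Ind$ is closed under countable unions and intersections, and contains all Borel sets.

Write $g\prec h$ if $|g|<|h|$, and $g\preceq h$ if $g$ is true and $|g|\le|h|$.

\begin{lem}[Stage Comparison]\label{comparison}
For all gates $g,h$, the sets $\{y\colon g\prec h\}$ and $\{y\colon g\preceq h\}$ are in $\Ind$.
\end{lem}

\begin{proof}
From \eqref{eq:rank}, and from the fact that $X_\infty$ is a fixed point, we get
\begin{align*}
g\preceq h&\iff\{w\colon g_w\prec h\}\in K_g,\\
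g\prec h&\iff g\text{ is true and }\{w\colon g\preceq h_w\}\in\check K_h .
\end{align*}
For all old gates $g,h$ add three new ones. The gate $\langle g\preceq h\rangle$ has the kind $K_g$ and the inputs $\langle g_w\prec h\rangle$. The gate $e_{g,h}$ has the kind $\check K_h$ and the inputs $\langle g\preceq h_w\rangle$. Finally, $\langle g\prec h\rangle=g\wedge e_{g,h}$.

By the equivalences, the intended truth values form a fixed point. So a comparison gate is true only if its comparison holds. We prove the converse by induction on $|g|<\infty$, for all $h$ at once. Let $g\preceq h$. The gates $\langle g_w\prec h\rangle$ with $|g_w|<|g|$ are true by the induction hypothesis, and these $w$ form a set in $K_g$. Hence $\langle g\preceq h\rangle$ is true. As this holds for every $h$, the second equivalence shows that $\langle g\prec h\rangle$ is true whenever $g\prec h$.
\end{proof}

\begin{lem}\label{games}
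Let $\iota<\kappa$, with $\kappa$ odd. Then $\WW_{(\iota,\kappa)}=\Ind$ for some regular quantifier $\Q$.
\end{lem}

\begin{proof}
A \emph{board} is a countable game graph with an initial vertex. Each vertex either has an owner, a priority and two successors, or is an \emph{exit} labelled with an element of $I$. Given $S\subseteq I$, let Eve win in an exit iff its label is in $S$. The sets $S$ for which she has a winning strategy form the quantifier of the board.

Let $\Sigma$ be the alphabet of $W_{(\iota,\kappa)}$. Identify each pair $(u,\sigma)\in I\times(\Sigma\cup\{*\})$ with an element of $I$, by writing the word $u\sigma$ in a binary code of fixed length. Let $\Q$ be the quantifier of the following board. The play starts with $u=\varepsilon$. In the position $u$, Eve names a letter $\sigma=(p,j)$. Adam may go to the exit $(u,\sigma)$. If he does not, the player $p$ chooses $d\in\{0,1\}$. If $j=\kappa$, the play goes to the exit $(ud,*)$. Otherwise it passes through a vertex of priority $j$ to the position $ud$. Finite choices are split into binary ones, and all other vertices have the priority $\iota$. These rules can be followed by an alternating automaton reading $S$, so $\Q$ is regular.

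This board uses the priorities $\iota,\dots,\kappa-1$. Exchanging the players and adding $1$ to the priorities gives a board for $\check\Q$. For $\forall$, take an infinite path of priority $\kappa-1$ along which Adam may choose any exit. For $\exists$, take such a path of priority $\kappa$ for Eve. For $\top$ and $\bot$, take loops of priorities $\kappa-1$ and $\kappa$. So every kind has a board with priorities between $\iota$ and $\kappa$.

Given a circuit and $y$, turn each gate $g$ into a vertex of priority $\kappa$ that leads to a copy of the board for $K_g$. Identify the exits labelled $w$ in this copy with $g_w$. Eve wins from each true gate, by induction on the rank. From a false gate, Adam can either win inside the board or reach another false gate. He also wins each play that visits gates infinitely often, so he wins from all false gates. The unfolding of this game from a given gate depends continuously on $y$. Hence $\Ind\subseteq\WW_{(\iota,\kappa)}$.

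For the converse, consider the circuit over the space of $\Sigma$-labelled trees $t$ with gates $g^v$ of the kind $\Q$, for $v\in I$. The input $(u,*)$ of $g^v$ is $g^{vu}$. Its input $(u,\sigma)$ has the kind $\top$ if $t(vu)=\sigma$, and $\bot$ otherwise. The remaining inputs have the kind $\bot$. In the game of this circuit Eve has to name the actual letters of $t$, and then Adam loses if he questions them. What remains is the game on $t$, with some extra moves that do not affect the winner. So $g^\varepsilon$ defines $W_{(\iota,\kappa)}$.
\end{proof}

\section{Circuits under Test}\label{sect:undertest}

We now construct a pair of regular languages which computes all sets in $\Ind$ if $M$ runs forever, and which lies inside $\Ind$ if $M$ halts. The case to keep in mind is $\Ind=\Pi^1_1$.

Consider trees with the directions $0,1,\da,\db,\dpp_1,\dpp_2$ over the alphabet $\mathcal K\times\Theta$. Let $V$ consist of the root and of the nodes that end with $\da$, $\db$, $\dpp_1$ or $\dpp_2$. Each node can be written uniquely as $vw$, with $v\in V$ and $w\in I$.

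Make $V$ a circuit over the space of these trees. The kind of $v$ is the first component of $t(v)$, and its inputs are $v_w=vw\da$. The gate $vw\db$ is the \emph{twin} of $vw\da$. The gates that end with $\db$ are called \emph{marked}.

For $v\in V$, the second components of the letters $t(vw)$, $w\in I$, form a labelling $I\to\Theta$. Let $\theta_v$ be the test it carries, if there is one. The tree is \emph{proper} if $\theta_v$ exists for all $v\in V$. For $X\subseteq V$ put
\begin{align*}
X^v&=\{(w,i)\in\Ports(\theta_v)\colon vw\dpp_i\in X\},\\
c_X(v)&=\text{the number of marked prefixes of $v$ that belong to $X$, modulo $2$}.
\end{align*}
Here $v$ counts as a prefix of itself. The set $X$ is \emph{consistent} if
\begin{enumerate}
\item[(C1)] $vw\da\in X\iff vw\db\in X$, for all $v\in V$ and $w\in I$;
\item[(C2)] $\theta_v$ accepts $(X^v,c_X(v))$, for all $v\in V$ such that $\theta_v$ exists.
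\end{enumerate}
For $i=0,1$ define
\[
L_i=\{t\colon t\text{ is proper, }X_\infty\text{ is consistent, and }[\varepsilon\in X_\infty]=i\}.
\]
Since $\Q$ is regular, $X_\infty$ is definable in MSO. So $L_0$ and $L_1$ are disjoint regular languages, computable from $M$.

\begin{prop}\label{unlocked}
If $M$ does not halt, then $(L_0,L_1)$ computes every set in $\Ind$.
\end{prop}

\begin{proof}
Let $A$ be defined by a gate $g$ of a circuit $G$ over $Y$. Add constant gates to $G$, and close it under binary $\wedge$ and $\vee$. Then every monotone Boolean function of the truth values of finitely many gates is the truth value of a gate.

We define a map $\gamma\colon V\to G$ and tests $\theta_v$ by recursion, independently of $y$. Let $\gamma(\varepsilon)=g$. Suppose that $\gamma$ is defined on all prefixes of $v$ that are in $V$, and let $u_1,\dots,u_m$ be the marked ones. Apply Lemma \ref{certify} to the sum of $m$ bits modulo $2$. It gives a test $\theta_v$ and sets $X(x)$. Put
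\[
\gamma(vw\da)=\gamma(vw\db)=\gamma(v)_w .
\]
Let $\gamma(vw\dpp_i)$ be a gate that is true iff $(w,i)\in X(x)$, where $x$ is the tuple of truth values of $\gamma(u_1),\dots,\gamma(u_m)$. Such a gate exists because $X(x)$ is monotone in $x$.

Let $f(y)$ be the tree in which each $v\in V$ has the test $\theta_v$ and the kind that $\gamma(v)$ has for $y$. The unused components of the letters are fixed arbitrarily. The map $f$ is continuous, and $f(y)$ is proper. As $\gamma$ preserves kinds and inputs, $v$ is true for $f(y)$ iff $\gamma(v)$ is true for $y$. So $X_\infty$ satisfies (C1) and (C2) by construction, and $f(y)\in L_{[y\in A]}$.
\end{proof}

The definition of $L_i$ asks only for the last stage to be consistent. We shall see that if the induction is long, this forces many earlier stages to be consistent too. When $M$ halts, there is no room for them.

\begin{lem}\label{fewstages}
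Suppose that $M$ halts and $t$ is proper. If $\delta_0<\dots<\delta_N$ are ordinals and all the stages $X_{\delta_j}$ are consistent, then $X_{\delta_N}=X_\infty$.
\end{lem}

\begin{proof}
First observe that if $\beta<|v|<\infty$, then $\beta\le|v_w|<|v|$ for some $w$. Otherwise the inputs of rank below $|v|$ would all have rank below $\beta$, and \eqref{eq:rank} would give $|v|\le\beta$. Repeating this, we get from $v$ to a gate of rank exactly $\beta$ by a nonempty finite sequence of steps from a gate to its input. None of these steps enters a marked gate.

Write $Y_j=X_{\delta_j}$. For $j<N$, say that a gate has \emph{level} $j$ if it is in $Y_{j+1}\setminus Y_j$. Then $c_{Y_j}(v)\ne c_{Y_{j+1}}(v)$ iff $v$ has an odd number of marked prefixes of level $j$.

Assume that $Y_N\ne X_\infty$, and take a true gate $v^N$ of rank at least $\delta_N$. We construct gates $v^{N-1},\dots,v^0$, each extending the previous one, so that $v^j$ has level $j$. Given $v^{j+1}$, we have $\delta_j<|v^{j+1}|<\infty$. The observation leads from $v^{j+1}$ to a gate $u$ of rank $\delta_j$ that ends with $\da$. It has level $j$. So does its twin, because $Y_j$ and $Y_{j+1}$ satisfy (C1). If $v^N$ has an odd number of marked prefixes of level $j$, let $v^j=u$. Otherwise let $v^j$ be the twin of $u$.

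The marked prefixes of $v=v^0$ are the marked prefixes of $v^N$ and the twins we have chosen. So for each $j<N$, an odd number of them have level $j$. Hence the colours $c_{Y_0}(v),\dots,c_{Y_N}(v)$ alternate, while $Y_0^v\subseteq\dots\subseteq Y_N^v$. By (C2), the test $\theta_v$ accepts all the pairs $(Y_j^v,c_{Y_j}(v))$. This contradicts Lemma \ref{bounded}.
\end{proof}

To find consistent stages we add new gates to the circuit $V$, and use their ranks as clocks. In what follows, $X_\alpha$ and $X_\infty$ still denote subsets of $V$. The next lemma is a closing-off argument carried out inside $\Ind$.

\begin{lem}[Reflection Lemma]\label{reflection}
Let $z$ be a gate in an extension of the circuit $V$. Some further extension has a gate $z^*$ such that for every tree $t$:
\begin{enumerate}[\em(1)]
\item if $z^*$ is true, then $|z|<|z^*|$ and $X_{|z^*|}$ is consistent;
\item if $z$ is true and $X_\infty$ is consistent, then $z^*$ is true.
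\end{enumerate}
\end{lem}

\begin{proof}
Split consistency into countably many \emph{requirements}. There is one for each instance of (C1). There is also one for each $v\in V$ and each test $\theta$, saying that if $\theta_v=\theta$, then $\theta$ accepts $(X^v,c_X(v))$. For each requirement $\rho$ there is a finite set $F_\rho\subseteq V$ such that whether $X$ satisfies $\rho$ depends only on $X\cap F_\rho$ and on a clopen property of $t$.

Let $g$ be a gate in any extension. If $g$ is true, then for $u\in V$ we have
\[
u\in X_{|g|}\iff u\prec g,\qquad u\notin X_{|g|}\iff g\preceq u .
\]
So the condition ``$g$ is true and $X_{|g|}$ satisfies $\rho$'' is a finite positive combination of the truth of $g$, clopen conditions, and comparisons. By Lemma \ref{comparison}, we can add a gate $s_{\rho,g}$ that defines it. Now add the gate
\[
z^+=\bigwedge_\rho\ \bigvee_{u\in F_\rho\cup\{z\}}\bigl((z\wedge u)\wedge s_{\rho,\,z\wedge u}\bigr).
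\]

Suppose that $z^+$ is true. For each $\rho$, take a disjunct of the least rank, and let $\beta=|z\wedge u|$ for the corresponding $u$. Then
\begin{equation}\label{eq:between}
|z|<\beta<|z^+|\quad\text{and}\quad X_\beta\text{ satisfies }\rho .
\end{equation}

Suppose next that $z$ is true and $X_\infty$ is consistent. For each $\rho$, let $u$ be a true gate of the greatest rank in $F_\rho\cup\{z\}$. Then $z\wedge u$ is true, and $X_{|z\wedge u|}\cap F_\rho=X_\infty\cap F_\rho$. So $s_{\rho,z\wedge u}$ is true as well. Hence $z^+$ is true.

Let $z^{(0)}=z$, $z^{(k+1)}=(z^{(k)})^+$, and $z^*=\bigwedge_k z^{(k)}$. Only countably many gates have been added. Claim (2) follows from the previous paragraph. For (1), let $z^*$ be true. The ranks $|z^{(k)}|$ increase strictly, and their supremum is the limit ordinal $\delta=|z^*|$. By \eqref{eq:between}, each $\rho$ is satisfied by $X_\beta$ for arbitrarily large $\beta<\delta$. Since $F_\rho$ is finite, $X_\beta\cap F_\rho=X_\delta\cap F_\rho$ for all sufficiently large $\beta<\delta$. So $X_\delta$ satisfies $\rho$.
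\end{proof}

\begin{prop}\label{locked}
If $M$ halts, then $L_0$ and $L_1$ are both in $\Ind$.
\end{prop}

\begin{proof}
Let $z$ be a gate of the kind $\top$, and put $z_0=z^*$ and $z_{j+1}=z_j^*$ for $j<N$. Let $t$ be proper. If $X_\infty$ is consistent, then $z_N$ is true, by Lemma \ref{reflection}~(2). Conversely, let $z_N$ be true. By Lemma \ref{reflection}~(1), we have $|z_0|<\dots<|z_N|$, and all the stages $X_{|z_j|}$ are consistent. By Lemma \ref{fewstages}, $X_\infty=X_{|z_N|}$, and in particular $X_\infty$ is consistent. Therefore
\begin{align*}
L_0&=\{t\colon t\text{ is proper, }z_N\text{ is true, and }z_N\preceq\varepsilon\},\\
L_1&=\{t\colon t\text{ is proper, }z_N\text{ is true, and }\varepsilon\prec z_N\}.
\end{align*}
Being proper is a Borel condition, so both sets are in $\Ind$ by Lemma \ref{comparison}.
\end{proof}

Corollary \ref{classes}~(1) already follows. For $\Ind=\Pi^1_1$, the language $L_0$ is coanalytic if $M$ halts, and $\Sigma^1_1$-hard if it does not.

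\section{Iteration}\label{sect:iteration}

To widen the gap between the two cases, we let the letters of a tree be computed by other trees, to any well-founded depth. Related constructions were used by Hummel \cite{hummel} to obtain topologically hard unambiguous languages.

Let $\Dir$ and $\Sigma$ be the directions and the alphabet of $L_0$ and $L_1$; they are disjoint. Consider a tree $s$ with the directions $\Dir\cup\Sigma$ over the alphabet $\{0,1,\mathsf{nand},\mathsf{call}\}$. Let $Z_0,Z_1$ be the least sets of its nodes closed under the following rules, where $i,j,k\in\{0,1\}$.
\begin{enumerate}[$\bullet$]
\item If $s(x)=i$, then $x\in Z_i$.
\item If $s(x)=\mathsf{nand}$, $x0\in Z_j$ and $x1\in Z_k$, then $x\in Z_{1-jk}$.
\item If $s(x)=\mathsf{call}$, and there is $t\in L_i$ such that $xu\sigma\in Z_{[t(u)=\sigma]}$ for all $u\in\Dir^*$ and $\sigma\in\Sigma$, then $x\in Z_i$.
\end{enumerate}
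Applied to disjoint sets, the rules produce disjoint sets, because $j$, $k$ and $t$ are then uniquely determined. By transfinite induction, $Z_0\cap Z_1=\emptyset$. Put $\widehat L_i=\{s\colon\varepsilon\in Z_i\}$. The rules are monotone and definable in MSO. So $\widehat L_0$ and $\widehat L_1$ are disjoint regular languages, computable from $M$.

\begin{thm}\label{gapthm}
Let $\Q$ be any regular quantifier. If $M$ halts, then $\widehat L_1\in\Ind$. If $M$ does not halt, then $\widehat L_1$ is $\CC(\Ind)$-hard.
\end{thm}

\begin{proof}
Suppose that $M$ does not halt. We show that $(\widehat L_0,\widehat L_1)$ computes all sets in $\CC(\Ind)$. By the first two rules, the sets it computes include the clopen sets and are closed under finite Boolean combinations. Let it compute $A_0,A_1,\ldots\subseteq Y$, and let $B\subseteq 2^\omega$ be in $\Ind$. By Proposition \ref{unlocked}, $(L_0,L_1)$ computes $B$ by some continuous $f$. Put $t_y=f(([y\in A_n])_n)$.

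For $u\in\Dir^*$ and $\sigma\in\Sigma$, the set $\{y\colon t_y(u)=\sigma\}$ is a finite Boolean combination of the sets $A_n$, since the letter in $u$ depends on finitely many coordinates of the argument of $f$. So this set is computed by some map $f_{u,\sigma}$. The nodes $u\sigma$ form an antichain. Send $y$ to the tree that has the subtree $f_{u,\sigma}(y)$ in each node $u\sigma$, and the letter $\mathsf{call}$ everywhere else. This continuous map computes the set \eqref{eq:operation}, as required.

Now suppose that $M$ halts. By Proposition \ref{locked}, there is a circuit $G$ with gates $o_0,o_1$ defining $L_0,L_1$. We may assume that all its gates have constant kinds, except for \emph{atoms} defining the sets $\{t\colon t(u)=\sigma\}$. Indeed, a gate $g$ can be replaced with $\bigvee_{K\in\mathcal K}(e_K\wedge g^K)$. Here $g^K$ has the constant kind $K$ and the inputs of $g$, and $e_K$ is a finite positive combination of atoms and constants expressing that $K_g=K$.

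We build a circuit over the space of trees $s$, with a gate $g_{x,i}$ for each node $x$ and each $i\in\{0,1\}$. For each $x$ it contains a copy of $G$ in which the atom ``$t(u)=\sigma$'' is replaced with $g_{xu\sigma,1}$. Let $o_{x,i}$ be the copy of $o_i$. The gate $g_{x,i}$ is the disjunction of the three conditions
\begin{gather*}
s(x)=i,\qquad\qquad
s(x)=\mathsf{nand}\ \wedge\bigvee_{1-jk=i}(g_{x0,j}\wedge g_{x1,k}),\\
s(x)=\mathsf{call}\ \wedge\ o_{x,i}\ \wedge\bigwedge_{u\in\Dir^*}\ \bigvee_{\tau\in\Sigma}\ \bigwedge_{\sigma\in\Sigma}g_{xu\sigma,[\tau=\sigma]} .
\end{gather*}

Freeze the gates $g_{x,i}$ at the values given by some pair of disjoint sets of nodes, and evaluate the other gates by the least fixed point. The last conjunct says that the values in the nodes $xu\sigma$ describe a tree $t$. If they do, then $o_{x,i}$ is true iff $t\in L_i$. So on disjoint pairs, the three conditions express exactly the three rules.

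Applying this to $(Z_0,Z_1)$, we obtain a fixed point of the whole circuit. Hence $g_{x,i}$ is true only if $x\in Z_i$. In particular, the sets $\{x\colon g_{x,i}\text{ is true}\}$, $i=0,1$, are disjoint. They are therefore closed under the rules, and so they are equal to $Z_0$ and $Z_1$. Thus $g_{\varepsilon,1}$ defines $\widehat L_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}~(1)]
If $\kappa$ is even, replace $\Gamma$ with its dual and $(\iota,\kappa)$ with $(\iota+1,\kappa+1)$. This preserves the hypothesis, so we may assume that $\kappa$ is odd. Take $\Q$ from Lemma \ref{games}. If $M$ halts, then $\widehat L_1\in\WW_{(\iota,\kappa)}\subseteq\Gamma$. If it does not, then $\widehat L_1$ is $\CC(\WW_{(\iota,\kappa)})$-hard, and so $\widehat L_1\notin\Gamma$.
\end{proof}

\section{The Borel Levels}\label{sect:borel}

In the Borel case the increasing chains of sets of ports come from nearby trees, instead of the stages of an induction. We use that an open condition which holds for a tree also holds for all trees close to it.

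Consider trees with the directions $0,1,\mathsf s,\mathsf e,\dpp_1,\dpp_2$ over $\Theta\times\{0,1\}$. A node $x$ is \emph{lit} if the second component of $t(x0^k)$ is $1$ for some $k$. This is an open condition. The nodes $v\in I$ are called \emph{positions}, and a position $v$ is \emph{dark} if the node $v\mathsf s$ is not lit.

For a position $v$, let $\theta_v$ be the test carried by the first components of $t(v\mathsf ew)$, $w\in I$, if there is one. Put
\begin{align*}
X_t(v)&=\{(w,i)\in\Ports(\theta_v)\colon v\mathsf ew\dpp_i\text{ is lit}\},\\
c_t(v)&=\text{the number of dark $u$ such that $u1$ is a prefix of $v$, modulo $2$}.
\end{align*}
Let $Z$ be the set of trees in which, for all positions $v$, the test $\theta_v$ exists and accepts $(X_t(v),c_t(v))$. It is a countable intersection of Boolean combinations of open sets, so $Z\in\Pi^0_2$. Define
\begin{align*}
R_0&=\{t\in Z\colon\text{every position is a prefix of a dark position}\},\\
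R_1&=\{t\in Z\colon\text{only finitely many positions are dark}\}.
\end{align*}
These are disjoint regular languages, with $R_0\in\Pi^0_3$ and $R_1\in\Sigma^0_3$.

\begin{prop}\label{borelhard}
If $M$ does not halt, then $(R_0,R_1)$ computes every $\Sigma^0_3$ set.
\end{prop}

\begin{proof}
Let $A\subseteq Y$ be $\Sigma^0_3$. Its complement is the intersection of a decreasing sequence of $\Sigma^0_2$ sets. As $Y$ is zero-dimensional, each of them is a countable disjoint union of closed sets. List all these closed sets, with repetitions, as $F_0,F_1,\ldots$. Then $y\in A$ iff $y\in F_n$ for only finitely many $n$.

In $f(y)$ we make a position of length $n$ dark iff $y\in F_n$. For each position $v$, the colour $c_{f(y)}(v)$ is then a fixed Boolean function of finitely many open conditions $y\notin F_n$. Lemma \ref{certify} gives a test $\theta_v$ for this function, and tells us which ports should be lit. The condition for each port is a monotone function of finitely many open conditions, so it is open.

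It remains to light a given node $x$ exactly when $y$ is in a given open set. Write this set as a union of clopen sets $O_k$, and put the bit $[y\in O_k]$ in $x0^k$. The resulting map $f$ is continuous, and $f(y)\in R_{[y\in A]}$.
\end{proof}

\begin{prop}\label{boreleasy}
If $M$ halts, then some set $S\in\Delta^0_3$ includes $R_1$ and is disjoint from $R_0$.
\end{prop}

\begin{proof}
Let $Z^d$ be the set of trees in $Z$ with no dark position of length $d$ or more, so that $R_1=\bigcup_dZ^d$. Let $\mathcal U$ be the least family of closed sets that contains the whole space and is closed under the operations
\[
U\mapsto\cl(U\cap Z^d),\qquad U\mapsto U\cap\{t\colon v\text{ is dark in }t\},
\]
where $\cl$ is the topological closure. This family is countable. Hence
\[
H=\bigcap_{U\in\mathcal U}\Bigl(\{t\colon t\notin U\}\cup\bigcup_d\cl(U\cap Z^d)\Bigr)
\]
is a $\Pi^0_3$ set, and clearly $R_1\subseteq H$. Disjoint $\Pi^0_3$ sets can be separated by a $\Delta^0_3$ set \cite[Theorem 22.16]{kechris}. So it suffices to show that $H\cap R_0=\emptyset$.

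Suppose that $t\in H\cap R_0$. Let $U_0$ be the whole space, and let $x_0=\varepsilon$. Given a set $U_j\in\mathcal U$ containing $t$ and a position $x_j$, use $t\in H$ to choose $d_j$ with $t\in\cl(U_j\cap Z^{d_j})$. Use $t\in R_0$ to choose a shortest position $v_{j+1}$ that has the prefix $x_j0^{d_j}$ and is dark in $t$. Put
\[
x_{j+1}=v_{j+1}1,\qquad
U_{j+1}=\cl(U_j\cap Z^{d_j})\cap\{t'\colon v_{j+1}\text{ is dark in }t'\}.
\]
Then $t\in U_{j+1}\subseteq U_j$.

Let $x=x_N$. Among the positions $u$ such that $u1$ is a prefix of $x$, exactly $v_1,\dots,v_N$ are dark in $t$. Take an open neighbourhood $O$ of $t$ in which none of the others is dark, and in which the test $\theta_x$ is the same as in $t$.

We choose trees $t_j\in O\cap U_j\cap Z^{d_j}$ for $j=N,N-1,\dots,0$. The tree $t_N$ exists because $t\in\cl(U_N\cap Z^{d_N})$. Next, $t_{j+1}$ belongs to $O\cap\cl(U_j\cap Z^{d_j})$. So we can take $t_j$ close enough to $t_{j+1}$ to have $X_{t_{j+1}}(x)\subseteq X_{t_j}(x)$.

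In $t_j$ the positions $v_1,\dots,v_j$ are dark, since $t_j\in U_j$. The positions $v_{j+1},\dots,v_N$ are not, since their lengths are at least $d_j$. So $c_{t_j}(x)$ is $j$ modulo $2$. As all the trees $t_j$ are in $Z$, the single test $\theta_x$ accepts all the pairs $(X_{t_j}(x),c_{t_j}(x))$. This contradicts Lemma \ref{bounded}.
\end{proof}

A family of trees $(t_k)_{k\in\omega^m}$ can be stored in one tree. Add two directions $\mathsf n$ and $\#$, and put $t_k$ in the node $\mathsf n^{k_1}\#\cdots\mathsf n^{k_m}\#$. Successive quantification over $k_1,\dots,k_m$ is then expressible in MSO.

\begin{proof}[Proof of Theorem \ref{main}~(2)]
Passing to the dual class if necessary, assume that $D_2(\Sigma^0_3)\subseteq\Gamma$. If $M$ halts, let $S$ be the set from Proposition \ref{boreleasy}. There are two cases.

\smallskip
\noindent\emph{1. $\Gamma$ does not include $\Sigma^0_4$.}
Let $L$ be the regular language of families $(t_k)_{k\in\omega}$ such that for some $k$ we have $t_0,\dots,t_{k-1}\in R_1$ and $t_k\in R_0$.

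Suppose that $M$ does not halt. Given $\Pi^0_3$ sets $C_k$, apply Proposition \ref{borelhard} to their complements. This reduces $\bigcup_kC_k$ to $L$. So $L$ is $\Sigma^0_4$-hard, and $L\notin\Gamma$.

Suppose that $M$ halts. Let $A_k$ be the $\Sigma^0_3$ set given by $t_0,\dots,t_{k-1}\in R_1$, and let $B_k$ be the $\Pi^0_3$ set given by $t_k\in R_0$. Let $P_k$ be the $\Delta^0_3$ set given by $t_0,\dots,t_{k-1}\in S$ and $t_k\notin S$. The sets $P_k$ are pairwise disjoint, and $A_k\cap B_k\subseteq P_k$. Hence
\[
L=\bigcup_k(A_k\cap B_k)=\bigcup_k(P_k\cap A_k)\setminus\bigcup_k(P_k\setminus B_k),
\]
and $L\in D_2(\Sigma^0_3)\subseteq\Gamma$.

\smallskip
\noindent\emph{2. $\Gamma$ includes $\Sigma^0_4$.}
Passing to the dual class, assume instead that $\Pi^0_4\subseteq\Gamma$. There is a greatest $n\ge3$ such that $\BC(\Sigma^0_n)\subseteq\Gamma$. Fix $B\in\BC(\Sigma^0_{n+1})\setminus\Gamma$.

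Each $\Sigma^0_{n+1}$ set is obtained by $n-2$ alternating number quantifiers from a family of $\Sigma^0_3$ sets, or from their complements if the last quantifier is existential. So there are $\Sigma^0_3$ sets $A_k$, $k\in\omega^{n-1}$, such that $y\in B$ iff the function $\xi(k)=[y\in A_k]$ satisfies a certain condition $\psi$. Here $\psi$ is a finite Boolean combination of conditions of the form
\[
\exists k_2\,\forall k_3\cdots\ \ \xi(i,k_2,\dots,k_{n-1})=e,
\]
with constants $i$ and $e$. It does not depend on $M$. Let $L$ be the regular language of families $(t_k)_{k\in\omega^{n-1}}$ such that all $t_k$ are in $R_0\cup R_1$, and $\xi(k)=[t_k\in R_1]$ satisfies $\psi$.

If $M$ does not halt, then $B\le_WL$ by Proposition \ref{borelhard}, and so $L\notin\Gamma$. If $M$ halts, we may replace $[t_k\in R_1]$ with $[t_k\in S]$ in the definition of $L$. Applied to $\Delta^0_3$ sets, the $n-2$ quantifiers give $\Sigma^0_n$ sets. So $L$ is the intersection of a $\Pi^0_4$ set with a set in $\BC(\Sigma^0_n)$. For $n=3$ this gives $L\in\Pi^0_4$, and for $n\ge4$ it gives $L\in\BC(\Sigma^0_n)$. In either case $L\in\Gamma$.
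\end{proof}

\begin{thebibliography}{99}

\bibitem{aczel} P.~Aczel. Quantifiers, games and inductive definitions. In \emph{Proc. Third Scandinavian Logic Symposium}, North-Holland, 1975.

\bibitem{an} A.~Arnold, D.~Niwi\'nski. Continuous separation of game languages. \emph{Fund. Inform.} 81 (2007).

\bibitem{population} N.~Bertrand, M.~Dewaskar, B.~Genest, H.~Gimbert, A.~Godbole. Controlling a population. \emph{Log. Methods Comput. Sci.} 15(3) (2019).

\bibitem{bcps} M.~Boja\'nczyk, F.~Cavallari, T.~Place, M.~Skrzypczak. Regular tree languages in low levels of the Wadge hierarchy. \emph{Log. Methods Comput. Sci.} 15(3) (2019). arXiv:1806.02041.

\bibitem{bradfield} J.~C.~Bradfield. Fixpoints, games and the difference hierarchy. \emph{RAIRO Theor. Inform. Appl.} 37 (2003), 1--15.

\bibitem{cms} F.~Cavallari, H.~Michalewski, M.~Skrzypczak. A characterisation of $\Pi^0_2$ regular tree languages. In \emph{Proc. MFCS 2017}.

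\bibitem{fms} A.~Facchini, F.~Murlak, M.~Skrzypczak. Index problems for game automata. \emph{ACM Trans. Comput. Log.} 17(4) (2016). arXiv:1506.02153.

\bibitem{finkel} O.~Finkel. Borel hierarchy and omega context free languages. \emph{Theoret. Comput. Sci.} 290 (2003). arXiv:1101.3443.

\bibitem{fs} O.~Finkel, P.~Simonnet. On recognizable tree languages beyond the Borel hierarchy. \emph{Fund. Inform.} 95 (2009). arXiv:0909.0393.

\bibitem{gmms} T.~Gogacz, H.~Michalewski, M.~Mio, M.~Skrzypczak. Measure properties of regular sets of trees. \emph{Inform. and Comput.} 256 (2017).

\bibitem{hummel} S.~Hummel. Unambiguous tree languages are topologically harder than deterministic ones. In \emph{Proc. GandALF 2012}.

\bibitem{kechris} A.~S.~Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{kuperberg} D.~Kuperberg. Positive first-order logic on words. In \emph{Proc. LICS 2021}.

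\bibitem{mayr} R.~Mayr. Undecidable problems in unreliable computations. \emph{Theoret. Comput. Sci.} 297 (2003).

\bibitem{minsky} M.~L.~Minsky. \emph{Computation: Finite and Infinite Machines}. Prentice-Hall, 1967.

\bibitem{moschovakis} Y.~N.~Moschovakis. \emph{Elementary Induction on Abstract Structures}. North-Holland, 1974.

\bibitem{murlak} F.~Murlak. The Wadge hierarchy of deterministic tree languages. \emph{Log. Methods Comput. Sci.} 4(4:15) (2008). arXiv:0812.1729.

\bibitem{gap} D.~Niwi\'nski, I.~Walukiewicz. A gap property of deterministic tree languages. \emph{Theoret. Comput. Sci.} 303 (2003).

\bibitem{rabin} M.~O.~Rabin. Decidability of second-order theories and automata on infinite trees. \emph{Trans. Amer. Math. Soc.} 141 (1969).

\bibitem{sw} M.~Skrzypczak, I.~Walukiewicz. Deciding the topological complexity of B\"uchi languages. In \emph{Proc. ICALP 2016}.

\bibitem{skurcz} J.~Skurczy\'nski. The Borel hierarchy is infinite in the class of regular sets of trees. \emph{Theoret. Comput. Sci.} 112 (1993).

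\bibitem{thomas} W.~Thomas. Languages, automata, and logic. In \emph{Handbook of Formal Languages}, vol.~3, Springer, 1997.

\bibitem{wagner} K.~Wagner. On $\omega$-regular sets. \emph{Inform. and Control} 43 (1979).

\end{thebibliography}

\end{document}
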